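\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{ml}{Main Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ch}[1]{\langle #1\rangle}

\begin{document}

\title[Heisenberg group actions on the plane]{Fixed points of Heisenberg\\ group actions on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the center of the five-dimensional integer Heisenberg group has a fixed point in every action of this group on the plane by homeomorphisms. No smoothness, bounded orbit or invariant measure is assumed. As a consequence we determine which finitely generated nilpotent groups with cyclic commutator subgroup act freely on the plane. We also obtain a local version of the theorem on arbitrary surfaces, and a case of the topological Zimmer conjecture on the sphere.
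\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Brouwer says that an orientation preserving homeomorphism of the plane with a bounded orbit has a fixed point. Franks, Handel and Parwani \cite{fhp} extended it to finitely generated abelian groups of $C^1$ diffeomorphisms. Nilpotent groups were treated by Firmo, Rib\'on and Velasco \cite{frv}, for generators close to the identity, and by Rib\'on \cite{ri} in the $C^1$ category. Translations show that a hypothesis such as a bounded orbit is needed in these results.

Without such a hypothesis a fixed point can only be forced by the relations of the group. On the line the situation is described by H\"older's Theorem: a group acting freely is abelian. A group acting freely on the plane and preserving the orientation is torsion free, and Le Roux \cite{lr} asked what the other obstructions are. He found torsion free groups without free actions by studying the relation $aba^{-1}=b^{-1}$. In a torsion free nilpotent group this relation implies $b=1$. Moreover, such a group acts faithfully on the line when it is finitely generated (see \cite{ff}), and hence on the plane.

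In this paper we prove a fixed point theorem for a nilpotent group of class two which has no hypothesis on the action. It answers Le Roux's question for the nilpotent groups with cyclic commutator subgroup, and in particular for all lattices in Heisenberg groups.

We write $[g,h]=ghg^{-1}h^{-1}$. The \emph{five-dimensional Heisenberg group} $H$ has generators $a_1,b_1,a_2,b_2$ and relations
\begin{equation}\label{pres}
[a_1,a_2]=[a_1,b_2]=[b_1,a_2]=[b_1,b_2]=1,\qquad [a_1,b_1]=[a_2,b_2].
\end{equation}
Its center is generated by $c=[a_1,b_1]$. The word length in these four generators is denoted by $|g|$. All actions are by homeomorphisms, and surfaces have no boundary.

\medskip

We can now state the results.

\begin{thm}\label{main}
In every action of $H$ on $\R^2$ the element $c$ has a fixed point.
\end{thm}

\begin{thm}\label{free}
Let $N$ be a finitely generated torsion free nilpotent group with cyclic commutator subgroup, and let $Z(N)$ be its center. The following are equivalent.
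\begin{itemize}
\item[(1)] $N$ has a free orientation preserving action on $\R^2$.
\item[(2)] $N$ has no subgroup isomorphic to $H$.
\item[(3)] The abelian group $N/Z(N)$ has rank at most two.
\end{itemize}
\end{thm}

The group $H$ is a nilpotent obstruction of the smallest possible size.

\begin{corol}\label{hirsch}
The least Hirsch length of a finitely generated torsion free nilpotent group with no free action on $\R^2$ is five.
\end{corol}

Theorem \ref{main} has a local form, valid on any surface whatever its Euler characteristic.

\begin{thm}\label{local}
Let $H$ act on a surface $\Sigma$. Let $U\subset\Sigma$ be a connected open set containing a point and its images under the four generators. If a simply connected open set $D$ contains $g(U)$ whenever $|g|\le4$, then $c$ has a fixed point in $D$.
\end{thm}

Taking for $U$ and $D$ concentric balls of radii $\varepsilon/5$ and $\varepsilon$, we obtain

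\begin{corol}
Let $\Sigma$ be a closed Riemannian surface and let $\varepsilon>0$ be smaller than its injectivity radius. If $H$ acts on $\Sigma$ and each generator moves every point by less than $\varepsilon/5$, then every ball of radius $\varepsilon$ contains a fixed point of $c$.
\end{corol}

Zimmer's conjecture predicts that a finite index subgroup of $\mathrm{SL}_n(\Z)$, $n\ge4$, acts on $S^2$ only through finite groups. For $C^2$ actions this is a theorem of Brown, Fisher and Hurtado \cite{bfh}. The analogue for homeomorphisms of the circle, with $n\ge3$, is due to Witte \cite{wi}. Theorem \ref{main} gives the following case of the problem for homeomorphisms of $S^2$. Here $e_{ij}$ denotes the elementary matrix with entry $1$ in position $(i,j)$.

\begin{thm}\label{zimmer}
Let $n\ge4$ and let a finite index subgroup $\Gamma$ of $\mathrm{SL}_n(\Z)$ act on $S^2$ preserving the orientation. Suppose that for some $q\ge1$ all the matrices $e_{ij}^q$, $i\ne j$, belong to $\Gamma$ and have connected fixed point sets. Then the action has finite image.
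\end{thm}

The projective action shows that this fails for $n=3$.

Finally we give an application to flat bundles over tori. Let $\Z^k$ act on the open annulus by homeomorphisms isotopic to the identity. Commutators of lifts to the universal covering are deck transformations. They define an alternating form $e\in H^2(\Z^k;\Z)$, the \emph{Euler class} of the action. Calegari \cite{ca} showed that it may be nonzero.

\begin{corol}\label{euler}
A class $e\in H^2(\Z^k;\Z)$ is the Euler class of such an action if and only if $e\wedge e=0$.
\end{corol}

The proof of Theorem \ref{main} uses the closed curves obtained by following the relations of $H$ along an orbit. If $c$ has no fixed point, we show that a random curve of this kind is unlikely to wind an odd number of times around a given point. This is incompatible with a degree computation. The quadratic isoperimetric inequality of $H$ only bounds the probability by a constant. To make it tend to zero we use the theorem of Cheeger and Kleiner \cite{ck} that the Heisenberg group has no bi-Lipschitz embedding in $L^1$.

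\medskip

Two problems are not settled here.
\begin{itemize}
\item[(i)] Which finitely generated nilpotent groups act freely on the plane? We do not know the answer for the product of two copies of the three-dimensional Heisenberg group $H_3$.
\item[(ii)] Does Theorem \ref{zimmer} hold for every $n\geq4$ without the hypothesis on the fixed point sets?
\end{itemize}

\begin{remark}
The plane in Theorem \ref{main} cannot be replaced by the annulus $\R\times\R/\Z$. Let $a_1$ and $a_2$ send $(x,y)$ to $(x,y+x)$ and $(x,y+\sqrt2\,x)$, and let $b_1$ and $b_2$ send it to $(x+\sqrt2,y)$ and $(x+1,y)$. These maps satisfy \eqref{pres}, and $c$ is an irrational rotation. Nor can the plane be replaced by $\R^3$, where we let $a_i$ add $x_i$ to $x_3$ and $b_i$ add $1$ to $x_i$.
\end{remark}

\section{A filling proposition}

In this section we decompose the loops of $H$ into squares spanned by commuting elements. The use of dilated relations for this purpose goes back to Gromov \cite{gr} and Young \cite{yo}.

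Let $\pi:H\to\Z^4$ be the abelianization. Its fibres, which are the cosets of the center, will be called \emph{columns}. Each element of $H$ has a unique expression $g=a_1^{x_1}b_1^{y_1}a_2^{x_2}b_2^{y_2}c^z$. It is standard that, up to bounded factors,
\begin{equation}\label{box}
|g|\asymp|x_1|+|y_1|+|x_2|+|y_2|+\sqrt{|z|}.
\end{equation}
In particular the ball $B_R=\{g\ ;\ |g|\le R\}$ satisfies $\#B_R\asymp R^6$ for $R\ge1$.

Consider the five pairs of words $(u_i,v_i)$, $1\le i\le5$, given by
$$(a_1,a_2),\quad(a_1,b_2),\quad(b_1,a_2),\quad(b_1,b_2),\quad(a_1a_2,\,b_1b_2^{-1}).$$

\begin{lemma}\label{five}
The words $\rho_i=[u_i,v_i]$ are defining relators for $H$. The centralizer of each $u_i$ and of each $v_i$ contains two elements with commutator $c$.
\end{lemma}

\begin{proof}
Modulo $\rho_1,\dots,\rho_4$ we have $\rho_5=[a_1,b_1][a_2,b_2^{-1}]$, which is trivial in $H$. Conversely, if the five relations hold then $[a_2,b_2^{-1}]=[a_1,b_1]^{-1}$ commutes with $b_2$. It is therefore equal to $[a_2,b_2]^{-1}$, and \eqref{pres} follows.

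For the second assertion use the pair $(a_2,b_2)$ in the centralizers of $a_1$ and $b_1$, and the pair $(a_1,b_1)$ in those of $a_2$ and $b_2$. Use $(a_1,v_5)$ in the centralizer of $u_5$, and $(u_5,b_1)$ in that of $v_5$.
\end{proof}

We work with finite chains with coefficients in $\Z/2$ in the Cayley graph of $H$. The group acts on them on the left. Let $\mathcal Z$ be the group of $1$-cycles. A word $w$ defines a path starting at the identity, and hence a chain $\ch w$. We use the same letter for a word and for the element it represents, so that $\ch{ww'}=\ch w+w\ch{w'}$. A \emph{relation} is a word representing the identity.

If the words $u$ and $v$ commute in $H$ we put
$$\square(u,v)=\ch{[u,v]}=(1+v)\ch u+(1+u)\ch v\in\mathcal Z .$$
This is symmetric in $u$ and $v$. Expanding both sides gives
\begin{equation}\label{add}
\square(u,vw)=\square(u,v)+v\,\square(u,w)
\end{equation}
when $u$ commutes with $v$ and $w$, and
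\begin{equation}\label{cube}
(1+w)\,\square(u,v)=(1+v)\,\square(u,w)+(1+u)\,\square(v,w)
\end{equation}
when $u,v,w$ commute pairwise. If $w$ and $w'$ represent the same element, commuting with $u$, then $\ch w+\ch{w'}$ is a cycle and
\begin{equation}\label{change}
\square(u,w)+\square(u,w')=(1+u)(\ch w+\ch{w'}).
\end{equation}

Set $Q_i(r)=\square(u_i^r,v_i^r)$. A translate of one of these five cycles is called a \emph{square of side $r$}. By \eqref{add},
\begin{equation}\label{tile}
Q_i(nr)=\sum_{0\le k,l<n}u_i^{rk}v_i^{rl}\,Q_i(r).
\end{equation}
By Lemma \ref{five} every cycle is a sum of squares of side $1$. The integers $1,2,4,\dots$ will be called \emph{dyadic}.

We need the following result of \cite{al}; see \cite{os} for a combinatorial proof.

\begin{prop}[Allcock]\label{dehn}
The group $H$ has a quadratic Dehn function. That is, in the free group, a relation of length $R$ is a product of $O(R^2)$ conjugates of the words $\rho_i^{\pm1}$.
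\end{prop}

\begin{prop}\label{fill}
There are a constant $K$ and, for each dyadic $r$, a constant $K_r$ with the following property. If $R\ge r$ and $w$ is a relation of length at most $R$, then $\ch w$ is a sum of
\begin{itemize}
\item[(1)] at most $KR^2/(rt)$ squares of side $t$, for each dyadic $t\le r$, and
\item[(2)] at most $K_rR$ further squares of side $1$.
\end{itemize}
\end{prop}

\begin{proof}
In this proof the constants implied by $O(\cdot)$ are independent of $r$ and $R$. Let $\delta$ be the substitution replacing each generator by its $r$-th power. It induces an injective endomorphism of $H$, which multiplies the coordinates $x_i,y_i$ by $r$ and the coordinate $z$ by $r^2$. By \eqref{box}, every element is at distance $O(r)$ from $\delta(H)$, and $|\delta(h)|\asymp r|h|$ uniformly in $r$.

Cut $w$ into $n\le2R/r$ subwords $w_1,\dots,w_n$ of length at most $r$. Choose words $s_j$ of length $O(r)$ with $w_1\cdots w_js_j\in\delta(H)$, taking $s_0$ and $s_n$ empty. The word $s_{j-1}^{-1}w_js_j$ has length $O(r)$ and represents an element of $\delta(H)$. So it is equal in $H$ to $\delta(w_j')$ for a word $w'_j$ of length $O(1)$. Thus $w'=w'_1\cdots w'_n$ is a relation of length $O(R/r)$. The cycle $\ch w+\ch{\delta(w')}$ is a sum of $n$ translates of cycles of relations of length $O(r)$, and it accounts for (2).

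By Proposition \ref{dehn}, $\ch{\delta(w')}$ is a sum of $O(R^2/r^2)$ translates of the cycles $\ch{\delta(\rho_i)}$. It remains to write each of these with $O(r/t)$ squares of side $t$ for each dyadic $t\le r$. For $i\le4$ we have $\ch{\delta(\rho_i)}=Q_i(r)$.

For commuting letters $a,b$ let $T_r(a,b)=\ch{a^rb^r}+\ch{(ab)^r}$. By \eqref{change},
$$\ch{\delta(\rho_5)}=Q_5(r)+(1+v_5^r)\,T_r(a_1,a_2)+(1+u_5^r)\,T_r(b_1,b_2^{-1}).$$
We have $T_1=0$ and $T_{2t}=(1+(ab)^t)\,T_t+a^t\,\square(a^t,b^t)$. Hence $T_r(a,b)$ is a sum of $r/(2t)$ translates of $\square(a^t,b^t)$ for each dyadic $t<r$. Since $\square(b_1^t,b_2^{-t})$ is a translate of $Q_4(t)$, this proves the proposition.
\end{proof}

\section{Parity functions and invariant measures}

In this section we introduce the objects which will record winding numbers, and we bound their frequencies by means of invariant measures.

Fix an integer $C\ge1$. A \emph{parity function} is a homomorphism $\omega:\mathcal Z\to\Z/2$ such that, for each $i$, every column contains at most $C$ elements $g$ with $\omega(gQ_i(1))=1$. Right multiplication permutes the columns, so we have

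\begin{lemma}\label{column}
If $\gamma$ is a sum of $k$ squares of side $1$ and $\omega$ is a parity function, then every column contains at most $Ck$ elements $g$ with $\omega(g\gamma)=1$.\qed
\end{lemma}

The parity functions form a compact metrizable totally disconnected space $\Omega$ for the topology of pointwise convergence. The group acts on it by $(g\omega)(\gamma)=\omega(g^{-1}\gamma)$. For $\gamma\in\mathcal Z$ put
$$A(\gamma)=\{\omega\in\Omega\ ;\ \omega(\gamma)=1\}.$$
These sets are compact and open, and they cover the locally compact space $\Omega^*=\Omega-\{0\}$. They satisfy
$$A(g\gamma)=gA(\gamma)\quad\mbox{and}\quad A(\gamma+\gamma')=A(\gamma)\,\triangle\,A(\gamma').$$

Let $\mathcal M$ be the set of $H$-invariant Radon measures $m$ on $\Omega^*$ such that $m(A(Q_i(1)))\le C$ for all $i$. Their total mass may be infinite. They are uniformly bounded on each $A(\gamma)$, and therefore on each compact set. So $\mathcal M$ is sequentially compact for vague convergence, and $m\mapsto m(A(\gamma))$ is continuous. Define
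$$\|\gamma\|=\sup_{m\in\mathcal M}m(A(\gamma)).$$
An \emph{$R$-block} is a subset of $H$ of the form $\pi^{-1}(y+\{-R,\dots,R\}^4)$ with $y\in\Z^4$.

\begin{prop}\label{count}
Let $\gamma\in\mathcal Z$. If $R$ is large enough, then
$$\#\{g\in E\ ;\ \omega(g\gamma)=1\}\le(\|\gamma\|+1)(2R+1)^4$$
for every $\omega\in\Omega$ and every $R$-block $E$.
\end{prop}

\begin{proof}
Otherwise there are $R_n\to\infty$, parity functions $\omega_n$ and $R_n$-blocks $E_n$ violating the inequality. Let $m_n$ be the sum of the Dirac masses at the points $g^{-1}\omega_n$, $g\in E_n$, divided by $(2R_n+1)^4$. Then $m_n(A(\gamma))>\|\gamma\|+1$ and $m_n(A(Q_i(1)))\le C$.

Let $W\subset\Omega^*$ be compact and open. It is covered by finitely many sets $A(\gamma')$. By Lemma \ref{column} there is a constant $C_W$ such that each column contains at most $C_W$ elements $g$ with $g^{-1}\omega_n\in W$. Thus $m_n(W)\le C_W$, and a subsequence converges vaguely to a Radon measure $m$.

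For fixed $h\in H$ the set $E_nh\,\triangle\,E_n$ consists of $O(R_n^3)$ columns. Hence $m_n(hW)-m_n(W)\to0$, and $m$ is invariant. So $m\in\mathcal M$ and $m(A(\gamma))\ge\|\gamma\|+1$, which is absurd.
\end{proof}

\section{Large squares}

By \eqref{tile} we have $\|Q_i(r)\|\le Cr^2$. In this section we improve this bound to $o(r^2)$.

We first recall the result of \cite{ck}, in its form for finite sets. A quantitative version is proved in \cite{ckn}. The group $H_3$ is generated by $a$ and $b$, subject to the relations saying that $c=[a,b]$ is central.

\begin{thm}[Cheeger--Kleiner]\label{ckthm}
For every $L$ there is a finite subset of $H_3$ which, with the word metric, has no embedding in an $L^1$ space with bi-Lipschitz distortion at most $L$.
\end{thm}

An \emph{$L^1$ pseudometric} is one of the form $\|F(h)-F(h')\|_1$, where $F$ takes values in an $L^1$ space.

\begin{lemma}\label{growth}
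Let $d$ be a left invariant pseudometric on $H_3$ which is a pointwise limit of $L^1$ pseudometrics, and put $\lambda(j)=d(1,c^j)$. There is no constant $M$ such that
$$\#\{j\in\Z\ ;\ \lambda(j)\le t\}\le Mt^2\quad\mbox{for all }t\ge1.$$
\end{lemma}

\begin{proof}
Suppose that $M$ exists. The function $\lambda$ is even and subadditive, so it is positive away from $0$. Since $d$ is bounded by a multiple of the word metric, $\lambda(j)\le L\sqrt{|j|}$ for some $L$.

Given $j\ge1$, let $n=\lfloor\sqrt j/\lambda(j)\rfloor$. The $j(n+1)$ integers $i+kj$, with $0\le i<j$ and $0\le k\le n$, are distinct, and $\lambda\le(L+1)\sqrt j$ at each of them. Hence $n+1\le M(L+1)^2$. This gives $\lambda(j)\ge\varepsilon\sqrt j$, with $\varepsilon=M^{-1}(L+1)^{-2}$.

Let $L_0=\max\{d(1,a),d(1,b)\}$. Let $d'$ be the sum of $d$ and of $L_0+1$ times the $\ell^1$ distance in the abelianization $\Z^2$. Then
$$d'(1,a^xb^yc^z)\ge|x|+|y|+\varepsilon\sqrt{|z|}.$$
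So $d'$ is bi-Lipschitz equivalent to the word metric. It is also a pointwise limit of $L^1$ pseudometrics. Therefore all finite subsets of $H_3$ embed in $L^1$ with uniformly bounded distortion, contradicting Theorem \ref{ckthm}.
\end{proof}

\begin{prop}\label{square}
For each $i$ the ratio $\|Q_i(r)\|/r^2$ tends to $0$ as $r\to\infty$ through dyadic values.
\end{prop}

\begin{proof}
We drop the index $i$. For $m\in\mathcal M$ let $s_m(r)=m(A(Q(r)))/r^2$. By \eqref{tile} it is nonincreasing along dyadic $r$. Suppose that the proposition is false. Then there are $\sigma_0>0$ and, for every dyadic $r$, a measure $m_r\in\mathcal M$ with $s_{m_r}(r)\ge\sigma_0$. A subsequential limit $m$ satisfies $s_m(r)\ge\sigma_0$ for every dyadic $r$. We fix this measure and put
$$\sigma=\lim_{r\to\infty}s_m(r)>0.$$

\emph{Step 1: a pseudometric.} Let $h$ commute with $u$, and represent it by a word $w$. By \eqref{add} the sequence $m(A(\square(u^p,w)))$ is subadditive in $p$, so the limit
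$$\ell_u(h)=\lim_{p\to\infty}\frac1p\,m\big(A(\square(u^p,w))\big)$$
exists. By \eqref{change}, another choice of $w$ changes the sequence by a bounded amount. So the limit depends only on $h$. If $h'$ also commutes with $u$ and is represented by $w'$, then \eqref{add} gives
$$\ell_u(h^{-1}h')=\lim_{p\to\infty}\frac1p\,m\big(A(\square(u^p,w))\,\triangle\,A(\square(u^p,w'))\big).$$
Thus $\ell_u(h^{-1}h')$ is a left invariant pseudometric on the centralizer of $u$, and it is a pointwise limit of $L^1$ pseudometrics. Define $\ell_v$ in the same way.

By Lemma \ref{five} there are homomorphisms from $H_3$ to the two centralizers sending $c$ to $c$. Pull back the two pseudometrics and add them. We obtain a pseudometric as in Lemma \ref{growth}, for which
$$\lambda(j)=\ell_u(c^j)+\ell_v(c^j).$$

\emph{Step 2: odd squares are isolated.} Fix a dyadic $r$ so large that $s_m(r)\le5\sigma/4$. Let $n$ be dyadic and let $p=nr$. By \eqref{tile}, $Q(p)$ is the sum of the $n^2$ squares $q_{kl}=u^{rk}v^{rl}Q(r)$. Let $\nu(\omega)$ be the number of pairs $(k,l)$ with $\omega(q_{kl})=1$. Then
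$$\int\nu\,dm\le\tfrac54\sigma p^2\quad\mbox{and}\quad m\{\nu\mbox{ is odd}\}=m(A(Q(p)))\ge\sigma p^2.$$
The function $\nu-\mathbf 1_{\{\nu\ \mathrm{odd}\}}$ is nonnegative, and it is at least $2$ where $\nu\ge2$. Consequently
\begin{equation}\label{isol}
m\{\nu\ge2\}\le\tfrac18\sigma p^2\quad\mbox{and}\quad m\{\nu=1\}\ge\tfrac78\sigma p^2.
\end{equation}

\emph{Step 3: translation by the center.} Fix $j\in\Z$ and a word $w$ representing $z=c^j$. Summing the $q_{kl}$ over one index gives $2n$ cycles, which we call \emph{strips}:
$$v^{rl}\,\square(u^p,v^r)\quad\mbox{and}\quad u^{rk}\,\square(u^r,v^p).$$
By \eqref{cube},
$$(1+z)\,\square(u^p,v^r)=(1+v^r)\,\square(u^p,w)+(1+u^p)\,\square(v^r,w).$$
So the set of $\omega$ taking different values on $\square(u^p,v^r)$ and on its $z$-translate has measure at most $2\ell_u(z)p+o(p)$. Here $p\to\infty$ with $r$ and $j$ fixed. The same holds for the other family of strips, with $\ell_v$ in place of $\ell_u$. Let $Y$ be the set of $\omega$ taking different values on some strip and on its $z$-translate. As $z$ is central and $m$ is invariant,
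\begin{equation}\label{strips}
m(Y)\le\big(2\lambda(j)/r+o(1)\big)p^2 .
\end{equation}

Suppose that $\omega\notin Y$, that $\nu(\omega)=1$ and that $\nu(z^{-1}\omega)\le1$. The arrays $(\omega(q_{kl}))$ and $(\omega(zq_{kl}))$ have the same sums over $k$ and the same sums over $l$. The first has exactly one nonzero entry and the second has at most one. So they are equal, and $\omega\in A(q_{kl})\cap zA(q_{kl})$ for some $(k,l)$.

Each of these $n^2$ intersections is a translate of $A\cap zA$, where $A=A(Q(r))$. From \eqref{isol} and \eqref{strips} we get
$$n^2\,m(A\cap zA)\ge\big(\tfrac78\sigma-\tfrac18\sigma-2\lambda(j)/r-o(1)\big)p^2.$$
Letting $n\to\infty$, we conclude that
\begin{equation}\label{overlap}
m(A\cap c^jA)\ge\tfrac12\sigma r^2\quad\mbox{whenever}\quad\lambda(j)\le\sigma r/8.
\end{equation}

\emph{Step 4: counting in a column.} The cycle $Q(r)$ is a sum of $r^2$ squares of side $1$. By Lemma \ref{column}, each $\omega$ belongs to $c^jA$ for at most $Cr^2$ values of $j$. Hence
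$$\sum_{j\in\Z}m(A\cap c^jA)\le Cr^2\,m(A)\le2C\sigma r^4.$$
Comparing with \eqref{overlap} gives
$$\#\{j\ ;\ \lambda(j)\le\sigma r/8\}\le4Cr^2$$
for all large dyadic $r$. This contradicts Lemma \ref{growth}.
\end{proof}

\section{The main lemma}

We now pass from squares to arbitrary relations. The constant $C$ in the definition of a parity function is still fixed.

\begin{ml}
For every $\varepsilon>0$ there is $R_0$ such that
$$\#\{g\in B_R\ ;\ \omega(g\ch w)=1\}\le\varepsilon R^6$$
for every integer $R\ge R_0$, every parity function $\omega$ and every relation $w$ of length at most $6R$.
\end{ml}

\begin{proof}
For dyadic $t$ put $\varepsilon_t=(\max_i\|Q_i(t)\|+1)/t^2$. By Proposition \ref{square} we have $\varepsilon_t\to0$. Therefore the sum over dyadic $t$
$$\eta_r=\sum_{t\le r}\frac tr\,\varepsilon_t$$
tends to $0$ as the dyadic integer $r$ tends to infinity.

Fix $r$, and take $R\ge r$ so large that Proposition \ref{count} applies to all the $Q_i(t)$ with $t\le r$. For every $h\in H$ the set $B_Rh$ lies in an $R$-block. So, if $q$ is any square of dyadic side $t\le r$, there are at most $\varepsilon_tt^2(2R+1)^4$ elements $g\in B_R$ with $\omega(gq)=1$.

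Decompose $\ch w$ by Proposition \ref{fill}. If $\omega(g\ch w)=1$, then $\omega(gq)=1$ for one of the squares $q$ of the decomposition. The number of such $g\in B_R$ is thus at most
$$(2R+1)^4\big(36K\eta_rR^2+6K_r\varepsilon_1R\big).$$
It suffices to choose first $r$ and then $R$ large.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{local}}

We shall use two classical results. The first belongs to Brouwer's theory of plane homeomorphisms (see \cite{gu}). The second is the local lemma of \cite{el}.

\begin{prop}[Brouwer]\label{brouwer}
Let $f$ be an orientation preserving homeomorphism of $\R^2$ without fixed points. If an open disk $W$ is disjoint from $f(W)$, then it is disjoint from $f^j(W)$ for all $j\ne0$. In particular $f$ has no periodic points.
\end{prop}

\begin{prop}[Erd\H os--Lov\'asz]\label{lll}
Consider finitely many events, each of probability at most $1/(4d)$, where $d\ge1$. If each is independent of the family formed by all but at most $d$ of the others, then with positive probability none of them occurs.
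\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $H$ acts on $\R^2$ and that $c$ has no fixed point. Being a commutator, $c$ preserves the orientation.

\emph{Step 1: winding numbers.} Choose $x_0\in\R^2$. For each generator $s$ let $\alpha_s$ be the segment from $x_0$ to $s(x_0)$. Let $\varphi$ be the equivariant map from the Cayley graph to $\R^2$ which sends the edge from $g$ to $gs$ to the path $g(\alpha_s)$. Fix a closed round disk $\Delta$ containing the four segments and the images of the five loops $\rho_i$.

Cover $\Delta$ by finitely many open disks, each disjoint from its image under $c$, and let $C$ be their number. By Proposition \ref{brouwer} an orbit of $c$ visits $\Delta$ at most $C$ times. This means that
\begin{equation}\label{visits}
\mbox{for each $x$, every column has at most $C$ elements $g$ with $x\in g(\Delta)$.}
\end{equation}

The image of $\varphi$ is a countable union of arcs and points, so its complement $X$ is dense. For $x\in X$ and $\gamma\in\mathcal Z$ let $\omega_x(\gamma)$ be the class of $\varphi(\gamma)$ in $H_1(\R^2-\{x\};\Z/2)=\Z/2$. For a loop this is the winding number around $x$ modulo $2$. If $x\notin g(\Delta)$, then the image of the loop $gQ_i(1)$ contracts in $g(\Delta)$, so $\omega_x(gQ_i(1))=0$. By \eqref{visits}, $\omega_x$ is a parity function with constant $C$.

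\emph{Step 2: a random map.} Let $\varepsilon>0$ be small and $R\ge R_0$ large; they will be specified below. Take a Euclidean square $P$ whose interior contains all the sets $g(\Delta)$, $g\in B_{3R}$. Triangulate $P$ by a square grid with parallel diagonals. Each triangle then shares a vertex with at most twelve others.

We take the grid so fine that, for each triangle $T$, those sets $g(\Delta)$, $g\in B_{3R}$, which meet $T$ have a common point. This is possible because there are finitely many of these compact sets. By \eqref{visits},
\begin{equation}\label{hits}
\mbox{every column has at most $C$ elements $g\in B_{3R}$ with $g(\Delta)\cap T\ne\emptyset$.}
\end{equation}
Choose a point $x_T\in T\cap X$ for each triangle, and orient the edges of the triangulation arbitrarily. For each $h\in B_{2R}$ fix a word $w_h$ of length at most $2R$ representing it.

Assign to the vertices $y$ independent random elements $g_y$, uniformly distributed in $B_R$. To an edge from $y$ to $y'$ assign the path in the Cayley graph which starts at $g_y$ and follows $w_h$, where $h=g_y^{-1}g_{y'}$. Its vertices lie in $B_{3R}$. Composing with $\varphi$, we obtain a continuous map $F$ from the $1$-skeleton of the triangulation to the interior of $P$.

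Call a triangle $T$ \emph{bad} if the loop $F|_{\partial T}$ meets $T$ or has odd winding number around $x_T$.

\emph{Step 3: bad triangles are unlikely.} Write the elements assigned to the vertices of $T$ as $g$, $gh_1$, $gh_2$, with $g\in B_R$ and $h_1,h_2\in B_{2R}$. The loop of the Cayley graph assigned to $\partial T$ is the $g$-translate of the loop of a relation $w$. This relation has length at most $6R$ and depends only on $(h_1,h_2)$. We fix $(h_1,h_2)$ and count the possible $g$ for which $T$ is bad.

By the Main Lemma applied to $\omega_{x_T}$, the winding number is odd for at most $\varepsilon R^6$ values of $g$. If the loop meets $T$, then $gk(\Delta)$ meets $T$ for one of the at most $6R$ vertices $k$ of the loop of $w$, and $gk\in B_{3R}$. For each $k$, the element $gk$ ranges over at most $(2R+1)^4$ columns. By \eqref{hits} this case accounts for at most $6CR(2R+1)^4$ values of $g$. So the probability that $T$ is bad is at most
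$$\frac{(\#B_{2R})^2}{(\#B_R)^3}\,\big(\varepsilon R^6+6CR(2R+1)^4\big).$$
This bound does not depend on the triangulation. Since $\#B_R\asymp R^6$, we may choose $\varepsilon$ and then $R$ so that it is less than $1/48$.

Whether $T$ is bad depends only on the elements assigned to its vertices. Proposition \ref{lll}, with $d=12$, provides an assignment without bad triangles.

\emph{Step 4: the degree.} For this assignment the vector $F(y)-y$ never vanishes on the $1$-skeleton. Let $T$ be a triangle. Since $T$ is convex and disjoint from $F(\partial T)$, the maps $y\mapsto F(y)-y$ and $y\mapsto F(y)-x_T$ from $\partial T$ to $\R^2-\{0\}$ are homotopic. So $F(y)-y$ has even degree along $\partial T$. Adding over all triangles, it has even degree along $\partial P$.

On the other hand $F(\partial P)$ lies in the interior of $P$. Contracting $F|_{\partial P}$ linearly to an interior point shows that this degree is $1$. This contradiction proves the theorem.
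\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Suppose that $D$ is disjoint from $\Fix(c)$, and let $V$ be the component of $\Sigma-\Fix(c)$ containing it. Let $x_0\in U$ be the given point. Since $c$ is central, $H$ permutes the components of $\Sigma-\Fix(c)$. Each generator $s$ sends $x_0$ into $U\subset V$, so $V$ is invariant.

Choose paths $\alpha_s$ in $U$ from $x_0$ to $s(x_0)$, and define $\varphi$ as before. The words $\rho_i$ have length at most $8$, so the vertices of their loops lie in $B_4$. The images of these loops therefore lie in $D$, and are contractible in $V$.

Fix a point $\tilde x_0$ over $x_0$ in the universal covering $\widetilde V$. Lift each generator $s$ so that it sends $\tilde x_0$ to the end of the lift of $\alpha_s$ starting at $\tilde x_0$. Evaluated on these lifts, each $\rho_i$ is a deck transformation fixing $\tilde x_0$, hence the identity. By Lemma \ref{five} we obtain an action of $H$ on $\widetilde V$ covering the given one. In it $c$ has no fixed point.

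If $\widetilde V$ is a plane this contradicts Theorem \ref{main}. If it is a sphere this contradicts the Lefschetz Theorem, because $c$ preserves the orientation.
\end{proof}

\section{Proofs of Theorems \ref{free} and \ref{zimmer}}

We begin by constructing free actions. For the Klein bottle group, an action built from strips in a similar way appears in \cite{lr}.

\begin{prop}\label{exist}
Every semidirect product $\Z^k\rtimes\Z$ has a free orientation preserving action on $\R^2$.
\end{prop}

\begin{proof}
Let $\psi(x)=\max\{x,0\}$, and let $(s,t)\in\R^2$ act on the plane by
$$(x,y)\mapsto\big(x+t-s,\ y+s+\psi(x+t-s)-\psi(x)\big).$$
This action is conjugate to the action by the translations $(t-s,s)$, so it is free. It extends continuously to the strip $S=[-\infty,+\infty]\times\R$. The element $(s,t)$ translates the left boundary line by $s$ and the right one by $t$.

Take copies $S_n$ of $S$, $n\in\Z$, and glue the right boundary of $S_n$ to the left boundary of $S_{n+1}$. The result is a plane. Let the generator $b$ of the factor $\Z$ send each $S_n$ identically onto $S_{n+1}$. Choose an injective homomorphism $\tau:\Z^k\to\R$ and put $\tau_n(a)=\tau(b^{-n}ab^n)$. Let $a\in\Z^k$ act on $S_n$ as $(\tau_n(a),\tau_{n+1}(a))$.

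These maps agree on the boundary lines. Since $\tau_{n+1}(bab^{-1})=\tau_n(a)$, they define an orientation preserving action of the semidirect product. A nontrivial element of $\Z^k$ has no fixed point, because every $\tau_n$ is injective. An element outside $\Z^k$ displaces every open strip and every boundary line.
\end{proof}

\begin{lemma}\label{rank}
Let $N$ be a finitely generated group whose commutators are powers of a central element $z$ of infinite order, say $[g,h]=z^{\beta(g,h)}$. If the alternating form $\beta$ has rank at least four, there is an embedding $H\to N$ sending $c$ to a nontrivial power of $z$.
\end{lemma}

\begin{proof}
Take two pairs from a rational symplectic basis for $\beta$, and multiply them by a common denominator. This gives $a_1,b_1,a_2,b_2\in N$ satisfying \eqref{pres}, with $[a_1,b_1]$ a nontrivial power of $z$. The resulting homomorphism is injective on the center of the nilpotent group $H$, hence injective.
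\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Theorem \ref{main} shows that (1) implies (2). If $N$ is abelian, it embeds in $\R$ and all three conditions hold. Otherwise its commutator subgroup is infinite cyclic and meets the center nontrivially, so it is central. The form $\beta$ of Lemma \ref{rank} is nondegenerate on $N/Z(N)$, which is therefore free abelian of even rank. By that lemma, (2) implies (3).

If $N/Z(N)\cong\Z^2$, the preimage of a direct factor $\Z$ is an abelian normal subgroup of $N$ with infinite cyclic quotient. Proposition \ref{exist} then gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{hirsch}]
The group $H$ has Hirsch length five. A nonzero nilpotent Lie algebra over $\mathbb Q$ of dimension at most four has an abelian ideal of codimension one. By the Malcev correspondence, a nontrivial finitely generated torsion free nilpotent group of Hirsch length at most four is thus of the form $\Z^k\rtimes\Z$. Proposition \ref{exist} applies to it.
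\end{proof}

\begin{proof}[Proof of Corollary \ref{euler}]
If $e\wedge e\ne0$, then $e$ has rank at least four. Apply Lemma \ref{rank} to the group of all lifts. It gives an action of $H$ on the plane in which $c$ is a nontrivial deck transformation, contrary to Theorem \ref{main}.

If $e\wedge e=0$, then $e=\xi\wedge\zeta$ for two homomorphisms $\xi,\zeta:\Z^k\to\Z$. Following \cite{ca}, let $g\in\Z^k$ act on $\R\times\R/\Z$ by $(x,y)\mapsto(x+\zeta(g),\,y+\xi(g)x)$. The commutator of the lifts of $g$ and $h$ is the vertical translation by $\xi(g)\zeta(h)-\xi(h)\zeta(g)$, as required.
\end{proof}

The last argument is modelled on that of Witte \cite{wi} for the line.

\begin{proof}[Proof of Theorem \ref{zimmer}]
Let $\mathcal E$ be the finite set of the matrices $e_{ij}^q$. For $e\in\mathcal E$, call a component of $S^2-\Fix(e)$ a \emph{domain} of $e$. Since $\Fix(e)$ is nonempty and connected, each domain is homeomorphic to the plane. By a theorem of Brown and Kister \cite{bk}, an orientation preserving homeomorphism of $S^2$ leaves invariant each component of the complement of its fixed point set. Hence, by Proposition \ref{brouwer}, $e$ has no periodic point in its domains.

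We claim that every domain $V$ of an element $e\in\mathcal E$ is strictly contained in a domain of an element of $\mathcal E$. Renumbering, we may suppose that $e=e_{14}^q$. The elements
$$a_1=e_{12}^q,\quad b_1=e_{24}^q,\quad a_2=e_{13}^q,\quad b_2=e_{34}^q$$
satisfy \eqref{pres} with $c=e^q$. They commute with $e$, so they permute its domains. As $e^q$ has no fixed point in $V$, Theorem \ref{main} shows that one of them, say $f$, does not preserve $V$. Then $f(V)\cap V=\emptyset$, so $V$ lies in a domain $V'$ of $f$. Since $f(V')=V'$, the inclusion is strict. This proves the claim.

If there were any domain, the claim would give an infinite strictly increasing sequence of domains. Two of them would be domains of the same element of $\mathcal E$, which is impossible. Therefore all the elements of $\mathcal E$ act trivially. The kernel of the action is an infinite normal subgroup of $\Gamma$, so it has finite index by the Margulis Normal Subgroup Theorem \cite{ma}.
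\end{proof}

\end{document}
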